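\documentclass[11pt,a4paper]{article}

\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=3cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\renewcommand{\theenumi}{\roman{enumi}}
\renewcommand{\labelenumi}{(\theenumi)}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
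\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\Coh}{\operatorname{\mathbf{coh}}}
\newcommand{\Perf}{\operatorname{\mathbf{Perf}}}
\newcommand{\Sh}{\operatorname{\mathbf{Sh}}}
\newcommand{\Fl}{\operatorname{Fl}}
\newcommand{\Cone}{\operatorname{Cone}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Stab}{\operatorname{Stab}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\wt}{\widetilde}

\title{Universality of Categorical Localizations\\ of Toric and Flag Varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a proper dg category over $\bC$ with a full exceptional collection is a semiorthogonal component of a smooth projective toric variety, or of a flag variety, if and only if it is defined over a number field. We also show that toric Fano varieties and flag varieties can contain phantoms, and that the Bondal--Polishchuk transitivity conjecture fails for them.
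\end{abstract}

\section{Introduction}

Homological mirror symmetry (\cite{Kon}) predicts that the dg category $\Coh X$ of coherent sheaves on a Fano variety $X$ is the Fukaya--Seidel category of a holomorphic function. When this function is a Lefschetz fibration, its thimbles form a full exceptional collection, and a change of vanishing paths acts on the collection by mutations.

For toric varieties the prediction has a microlocal form, the coherent-constructible correspondence (\cite{FLTZ, Kuw}). If $\Sigma$ is a smooth fan of rank $d$, then
\begin{equation}\label{ccc}
\Coh X_\Sigma\simeq \Sh^w_{\Lambda_\Sigma}(T^d),
\end{equation}
where the right-hand side is Nadler's category of wrapped constructible sheaves (\cite{Nad}) for a conic Lagrangian $\Lambda_\Sigma\subset T^*T^d$. Ike and Kuwagaki (\cite{IK}) showed that the deletion of a toric divisor is mirror to a categorical localization, namely the quotient by microlocal skyscraper sheaves. Ganatra, Pardon and Shende (\cite{GPS}) proved that any shrinking of a microsupport condition is such a quotient.

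This raises the question of which categories are localizations of \eqref{ccc}. For a projective $X_\Sigma$, the localizations which are proper are the admissible subcategories of $\Coh X_\Sigma$. If all exceptional objects behaved like thimbles, one would expect the following.

\begin{conjecture}\label{conj}
Let $\cA$ be a category with a full exceptional collection of length $r$.
\begin{enumerate}
\item \textup{(Kuznetsov \cite[Conjecture~1.10]{Kuz})} Every exceptional collection of length $r$ in $\cA$ is full.
\item \textup{(Bondal--Polishchuk \cite{BP})} Any two full exceptional collections in $\cA$ are related by mutations and shifts.
\end{enumerate}
\end{conjecture}

Both statements hold for del Pezzo surfaces (\cite{KO}). A counterexample to (i) gives a \emph{phantom}, that is, a nonzero admissible subcategory with trivial Grothendieck group. The first phantoms were found on varieties of general type (\cite{BGKS, GO}), and Pirozhkov (\cite{Pi}) proved that $\bP^2$ has none. In general, (i) was disproved by Efimov (\cite{Ef}) and by Krah (\cite{Kr}), whose example is the blow-up of $\bP^2$ in ten general points. Statement (ii) was disproved for Fukaya categories of surfaces by Chang, Haiden and Schroll (\cite{CHS}). Toric varieties (\cite{Kaw}) and flag varieties are the two classical families with full exceptional collections. As far as we know, both statements have remained open for them, and no phantom was known on a toric or a homogeneous variety.

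We show that these two families already contain every category which could occur in them. Let $\bF_1$ be the blow-up of $\bP^2$ in a torus-fixed point, and let $\Fl_n$ be the variety of complete flags in an $n$-dimensional vector space. Throughout the paper,
\begin{equation}
W_n \text{ denotes either the toric Fano variety } (\bF_1)^n \text{ or the flag variety } \Fl_n.
\end{equation}
Our main theorem is the following.

\begin{theorem}\label{intromain}
Let $\cA$ be a proper pretriangulated dg category over $\bQ$ with a full exceptional collection. For every sufficiently large $n$, there is a semiorthogonal decomposition over $\bQ$
\begin{equation}
\Coh W_n=\langle \cA, F_1,\dots,F_s\rangle
\end{equation}
in which $F_1,\dots,F_s$ are exceptional objects.
\end{theorem}

Both parts of Conjecture~\ref{conj} therefore fail in both families.

\begin{theorem}\label{introapp}
Over $\bC$, the following hold for every sufficiently large $n$.
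\begin{enumerate}
\item There is an exceptional collection on $W_n$ of length $\operatorname{rank}K_0(W_n)$ which is not full. Its orthogonal is a phantom.
\item Mutations, shifts and autoequivalences together do not act transitively on the full exceptional collections of $\Coh W_n$. The number of orbits tends to infinity with $n$.
\end{enumerate}
\end{theorem}

The orbits in (ii) are distinguished arithmetically: every number field is the field of moduli of a full exceptional collection on $W_n$ for large $n$. We also show that the wrapped constructible sheaves on any compact real analytic manifold, with any Lagrangian microsupport containing the zero section, form a localization of \eqref{ccc} for the fan of some $(\bF_1)^n$ (Corollary~\ref{wrapped}).

In Appendix~\ref{app}, we determine exactly which categories with a full exceptional collection occur over $\bC$.

\begin{theorem}\label{introiff}
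Let $\cA$ be a proper pretriangulated dg category over $\bC$ with a full exceptional collection. The following are equivalent.
\begin{enumerate}
\item $\cA$ is an admissible subcategory of $\Coh X$ for a smooth projective toric variety $X$.
\item $\cA$ is an admissible subcategory of $\Coh \Fl_n$ for some $n$.
\item $\cA$ is defined over a number field.
\end{enumerate}
\end{theorem}

The closest earlier result is due to Orlov (\cite{Or2}), who embedded any such $\cA$ into a tower of projective bundles. His tower is built from $\cA$ and carries its moduli. Our targets are fixed in advance, and their exceptional collections have no moduli. In this respect the theorems resemble Murphy's law for moduli spaces (\cite{Va, Pay}). Like Orlov, we add one exceptional object at a time. The new step is to encode the gluing data by a filtered simplicial complex and to absorb that complex into a partially ordered set. The encoding is a derived version of the realization of persistence modules by Carlsson and Zomorodian (\cite{CZ}). The phantom in Theorem~\ref{introapp} is Krah's; what is new is the place where it is found.

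We do not estimate $n$. The method needs an exceptional pair with a one-dimensional space of morphisms, and it gives nothing for projective spaces, Grassmannians or toric surfaces.

The paper is organized as follows. Section~\ref{sec:prel} collects facts on exceptional collections and sheaves. Section~\ref{sec:main} contains the proof of Theorem~\ref{intromain}, and Section~\ref{sec:app} its applications. Appendix~\ref{app} treats number fields.

\section*{Notation}
The letter $k$ denotes a field of characteristic zero. We write $\hom(-,-)$ for the morphism complexes of a dg category, and all functors are derived. Modules over a dg category $\fa$ are contravariant unless otherwise stated, and $\Perf\fa$ is the dg category of perfect modules. An \emph{embedding} is a fully faithful quasi-functor. In a semiorthogonal decomposition $\langle\cA,\cB\rangle$, we have $\hom(\cB,\cA)\simeq0$.

\section{Preliminaries}\label{sec:prel}

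\subsection{Directed dg categories}

A dg category $\fa$ over $k$ with objects $a_1,\dots,a_r$ is \emph{directed} if $\hom(a_i,a_i)=k\cdot\id$, if $\hom(a_j,a_i)=0$ for $j>i$, and if all morphism complexes have finite-dimensional total cohomology. The representable modules then form a full exceptional collection of $\Perf\fa$, and an $\fa$-module is perfect if and only if its total cohomology is finite-dimensional. Conversely, every proper pretriangulated dg category with a full exceptional collection is quasi-equivalent to $\Perf\fa$ for a directed $\fa$. The image of an embedding of $\Perf\fa$ into a proper category is admissible (\cite{Bon}).

\begin{definition}
An embedding $\Phi\colon\cA\to\cB$ of proper categories with full exceptional collections is \emph{complemented} if
\begin{equation}
\cB=\langle\Phi(\cA),F_1,\dots,F_s\rangle
\end{equation}
for some exceptional objects $F_i$. We write $\cA\preceq\cB$ if a complemented embedding exists, and we write $\fa\preceq\fb$ for $\Perf\fa\preceq\Perf\fb$.
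\end{definition}

Complemented embeddings are stable under composition and under extension of the ground field. The subcategory generated by any subset of a full exceptional collection is complemented, since the other members can be mutated to the right of that subset.

For $N\in\Perf\fa$, the \emph{one-point extension} $\fa[N]$ is the directed dg category obtained by adding a last object $e$ with $\hom(a,e)=N(a)$. We have
\begin{equation}\label{onepoint}
\Perf\fa[N]=\langle\Perf\fa,e\rangle,\qquad \hom(C,e)\simeq\hom(C,N)\quad(C\in\Perf\fa).
\end{equation}
Up to quasi-equivalence, $\Perf\fa[N]$ depends only on the quasi-isomorphism class of $N$ up to shift. Every nonempty directed dg category is a one-point extension of the subcategory on all but its last object.

\subsection{Posets and filtered complexes}

All posets are finite. The linearization $kQ$ of a poset $Q$ has $\hom(q,q')=k$ for $q\le q'$, and $\hom(q,q')=0$ otherwise. It is directed for any linear extension of the order. We write $h_q$ for the module represented by $q$.

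Let $\mathbf{2}^n$ be the poset of subsets of $\{1,\dots,n\}$. If $n\ge\#Q$, the map $q\mapsto\{q'\mid q'\le q\}$ identifies $Q$ with a full subposet of $\mathbf{2}^n$. Hence
\begin{equation}\label{cube}
kQ\preceq k\mathbf{2}^n\qquad(n\ge\#Q).
\end{equation}

A \emph{$Q$-filtered complex} $K_\bullet$ is a finite simplicial complex $K$ with nonempty subcomplexes $K_q$ $(q\in Q)$ such that $K_q\subset K_{q'}$ for $q\le q'$. Its reduced rational chains $\wt C_*(K_\bullet)$ form a covariant $\bQ Q$-module, and its reduced rational cochains $\wt C^*(K_\bullet)$ form an object of $\Perf\bQ Q$.

We use the following consequence of Serre's finiteness theorem and Freudenthal's suspension theorem.

\begin{proposition}[\cite{Se}]\label{serre}
Let $K$ be a nonempty finite complex and $x\in\wt H_j(K;\bQ)$. For every sufficiently large $d$, some nonzero multiple of the $d$-fold suspension of $x$ is the image of the fundamental class under a map from $S^{j+d}$ to the $d$-fold suspension of $K$.
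\end{proposition}

\subsection{Wrapped constructible sheaves}

Let $Z$ be a compact real analytic manifold, and let $\Lambda\subset T^*Z$ be a closed conic subanalytic Lagrangian containing the zero section. The category $\Sh^w_\Lambda(Z)$ consists of the compact objects among the complexes of sheaves of $\bC$-vector spaces with microsupport in $\Lambda$ (\cite{Nad}).

\begin{proposition}[{\cite[Section~4]{GPS}}]\label{stop}
There is a triangulation $\cS$ of $Z$ whose conormal variety $\Lambda_\cS$ contains $\Lambda$, and $\Sh^w_{\Lambda_\cS}(Z)\simeq\Perf\bC Q$, where $Q$ is the poset of its simplices, suitably ordered. The category $\Sh^w_\Lambda(Z)$ is the idempotent completion of the quotient of $\Sh^w_{\Lambda_\cS}(Z)$ by finitely many microlocal skyscraper sheaves.
\end{proposition}

\subsection{Rigidity, and Krah's surface}

\begin{proposition}\label{rigid}
Let $X$ be a smooth projective variety over $\Qbar$. Every exceptional object of $\Coh X_\bC$ is defined over $\Qbar$, and its isomorphism class is fixed by the identity component $\Aut^0(X_\bC)$.
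\end{proposition}

\begin{proof}
By \cite{Lie}, the complexes $E$ with scalar endomorphisms and no negative self-extensions form a $\mathbb{G}_m$-gerbe over an algebraic space locally of finite type over $\Qbar$. The tangent space at $E$ is $\operatorname{Ext}^1(E,E)$. An exceptional object is therefore an isolated point of the base change of this space to $\bC$. Such a point is defined over $\Qbar$ and is fixed by any connected group.
\end{proof}

\begin{theorem}[{Krah \cite[Theorem~1.1]{Kr}}]\label{krah}
Let $S$ be the blow-up of $\bP^2_\bC$ in ten general points, with hyperplane class $H$ and exceptional curves $E_1,\dots,E_{10}$. Set $D_i=-6H+2\sum_jE_j-E_i$ and $F=-19H+6\sum_jE_j$. Then
\begin{equation}\label{krahcoll}
\bigl(\cO,\cO(D_1),\dots,\cO(D_{10}),\cO(F),\cO(2F)\bigr)
\end{equation}
is an exceptional collection which is not full.
\end{theorem}

\section{Main theorem}\label{sec:main}

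Theorem~\ref{intromain} is the following statement.

\begin{theorem}\label{main}
Let $\fa$ be a directed dg category over $\bQ$. Then $\Perf\fa\preceq\Coh W_n$ over $\bQ$ for every sufficiently large $n$.
\end{theorem}

The proof is completed at the end of this section. We first embed $\fa$ into a poset, one object at a time.

\begin{lemma}\label{extend}
Let $\Theta\colon\Perf\fa\to\Perf\fb$ be an embedding, where $\fa$ and $\fb$ are directed over $k$. Let $M\in\Perf\fb$, and let $N$ be the $\fa$-module $a\mapsto\hom(\Theta a,M)$. Then there is an embedding $\Perf\fa[N]\to\Perf\fb[M]$, and it is complemented if $\Theta$ is. In particular, this applies to any $N\in\Perf\fa$ with $M=\Theta N$.
\end{lemma}

\begin{proof}
Represent $\Theta$ by a dg functor $\theta$ from $\fa$ to h-projective perfect $\fb$-modules, and induce these modules to $\fb[M]$. By \eqref{onepoint}, the $\fa$-module $N'=\hom(\theta(-),e)$ is quasi-isomorphic to $N$. The assignments $a\mapsto\theta(a)$ and $e\mapsto e$ define a dg functor from $\fa[N']$ to $\Perf\fb[M]$ which is a quasi-isomorphism on morphism complexes. This gives the embedding.

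If $\Perf\fb=\langle\Theta\Perf\fa,F_1,\dots,F_s\rangle$, then
\begin{equation}
(\theta a_1,\dots,\theta a_r,F_1,\dots,F_s,e)
\end{equation}
is a full exceptional collection of $\Perf\fb[M]$. The image of the embedding is generated by a subset of it, and so it is complemented.
\end{proof}

The next lemma is the only place where we need the ground field to be $\bQ$.

\begin{lemma}\label{realize}
Let $Q$ be a poset and $N\in\Perf\bQ Q$. There are a $Q$-filtered complex $K_\bullet$ and an integer $d$ such that $\wt C^*(K_\bullet)\simeq N[-d]$.
\end{lemma}

\begin{proof}
Call a covariant $\bQ Q$-module $G$ \emph{realizable} if $G[d]\simeq\wt C_*(K_\bullet)$ for some $K_\bullet$ and $d$. By duality, it suffices to show that every $G$ with finite-dimensional total cohomology is realizable.

Let $p_q$ be the covariant projective module generated at $q$. Thus $p_q(q')=\bQ$ for $q'\ge q$, and $p_q(q')=0$ otherwise. Morphisms $p_q[j]\to G$ in the derived category correspond to classes in $H_j(G(q))$. The module $G$ is quasi-isomorphic to a bounded complex of finite sums of the $p_q$. Hence it is obtained from $0$ by finitely many steps of the form
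\begin{equation}
G'\longmapsto\Cone\bigl(x\colon p_q[j]\to G'\bigr).
\end{equation}
The zero module is realized by a point. It remains to show that such a step preserves realizability.

Suppose that $G'[d]\simeq\wt C_*(K_\bullet)$, and regard $x$ as an element of $\wt H_{j+d}(K_q;\bQ)$. Taking the join of $K$ and of every $K_{q'}$ with two new points replaces $d$ by $d+1$. By Proposition~\ref{serre}, after doing this sufficiently often, we have $j+d\ge1$ and there is a map $f\colon S^{j+d}\to K_q$ with $f_*[S^{j+d}]=cx$ for some $c\ne0$. By simplicial approximation, we may assume that $f$ is simplicial for a triangulation of the sphere.

Let $C_f$ be the simplicial mapping cone of $f$. It contains $K_q$ as a subcomplex, and each of its other simplices has a new vertex. Set $K'=K\cup_{K_q}C_f$ and
\begin{equation}
K'_{q'}=\begin{cases}K_{q'}\cup_{K_q}C_f&\text{if }q'\ge q,\\ K_{q'}&\text{otherwise.}\end{cases}
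\end{equation}
This is a $Q$-filtered complex, and there is an exact sequence of covariant modules
\begin{equation}
0\longrightarrow\wt C_*(K_\bullet)\longrightarrow\wt C_*(K'_\bullet)\longrightarrow p_q\otimes C_*(C_f,K_q)\longrightarrow0.
\end{equation}
The last term is quasi-isomorphic to $p_q[j+d+1]$. The connecting morphism is determined by its value at $q$, where it is $\pm f_*[S^{j+d}]=\pm cx$. Since $c$ is invertible in $\bQ$, we obtain $\wt C_*(K'_\bullet)\simeq\Cone(x)[d]$.
\end{proof}

We now absorb a filtered complex into a larger poset.

\begin{lemma}\label{absorb}
Let $K_\bullet$ be a $Q$-filtered complex. There is a poset $R$ such that
\begin{equation}
(\bQ Q)\bigl[\wt C^*(K_\bullet)\bigr]\preceq\bQ R.
\end{equation}
\end{lemma}

\begin{proof}
Let $Y$ be the poset of nonempty simplices of $K$, ordered by inclusion, and let $Y_q\subset Y$ consist of the simplices of $K_q$. Each $Y_q$ is closed downwards, and $Y_q\subset Y_{q'}$ for $q\le q'$. Set
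\begin{equation}
R=Y\sqcup Q\sqcup\{\infty\}.
\end{equation}
We keep the orders on $Y$ and on $Q$, declare $y<q$ exactly when $y\in Y_q$, and make $\infty$ the largest element. The two properties of the $Y_q$ show that this is a partial order.

For $q\in Q$, consider the bounded complex of projective $\bQ R$-modules
\begin{equation}
Z_q=\Bigl[\ \cdots\longrightarrow\bigoplus_{y_0<y_1}h_{y_0}\longrightarrow\bigoplus_{y_0}h_{y_0}\longrightarrow h_q\ \Bigr].
\end{equation}
Here $h_q$ is in degree $0$, and the sum in degree $-j-1$ is over the chains $y_0<\dots<y_j$ in $Y_q$. The differential is the alternating sum of the omissions of one element. The omission of $y_0$ uses the canonical map $h_{y_0}\to h_{y_1}$, or $h_{y_0}\to h_q$ if $j=0$. The inclusions $Y_q\subset Y_{q'}$ make $q\mapsto Z_q$ a functor on $Q$.

We compute $\hom(h_x,Z_q)=Z_q(x)$ for $x\in R$.
\begin{itemize}
\item If $x\in Y_q$, it is a shift of the augmented chain complex of the poset $\{y\in Y_q\mid y\ge x\}$. This poset has a least element, so the complex is acyclic.
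\item If $x\in Y\setminus Y_q$ or $x=\infty$, it is zero.
\item If $x\in Q$, it is $h_q(x)$, placed in degree $0$.
\end{itemize}
The quotient $Z_{q'}/h_{q'}$ is built from the modules $h_y$ with $y\in Y$. It follows that restriction to $h_{q'}$ is a quasi-isomorphism
\begin{equation}\label{ZZ}
\hom(Z_{q'},Z_q)\xrightarrow{\ \simeq\ }h_q(q')=\hom_{\bQ Q}(q',q).
\end{equation}
For $q'\le q$, it sends the structure map $Z_{q'}\to Z_q$ to the generator.

Next, $\hom(h_x,h_\infty)=\bQ$ for every $x\in R$. Hence $\hom(Z_q,h_\infty)$ is the augmented cochain complex of the barycentric subdivision of $K_q$, with the augmentation term in degree $0$. Thus
\begin{equation}\label{Zinf}
\hom(Z_\bullet,h_\infty)\simeq\wt C^*(K_\bullet)[-1]
\end{equation}
as $\bQ Q$-modules.

These computations show that
\begin{equation}
\bigl((Z_q)_{q\in Q},\ (h_y)_{y\in Y},\ h_\infty\bigr)
\end{equation}
is an exceptional collection, where $Q$ and $Y$ are listed in linear extensions of their orders. It is full, because $h_q$ lies in the subcategory generated by $Z_q$ and the $h_y$. By \eqref{ZZ} and \eqref{Zinf}, the objects $Z_q$ and $h_\infty$ generate a subcategory quasi-equivalent to $\Perf(\bQ Q)[\wt C^*(K_\bullet)]$. It is generated by a subset of a full exceptional collection, and so it is complemented.
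\end{proof}

\begin{proposition}\label{poset}
For every directed dg category $\fa$ over $\bQ$, there is a poset $R$ with $\fa\preceq\bQ R$.
\end{proposition}

\begin{proof}
We use induction on the number of objects. For one object there is nothing to prove. Write $\fa=\fa'[N]$, and choose a complemented embedding $\Theta\colon\Perf\fa'\to\Perf\bQ Q$. Lemma~\ref{extend} gives $\fa\preceq(\bQ Q)[\Theta N]$. By Lemma~\ref{realize}, $\Theta N$ is a shift of $\wt C^*(K_\bullet)$ for some $K_\bullet$. Lemma~\ref{absorb} then gives $(\bQ Q)[\Theta N]\preceq\bQ R$.
\end{proof}

It remains to find the cubes $\mathbf{2}^m$ in our varieties.

\begin{lemma}\label{geometry}
Over $\bQ$, we have $\Perf\bQ\mathbf{2}^m\preceq\Coh(\bF_1)^n$ for $n\ge m$, and $\Perf\bQ\mathbf{2}^m\preceq\Coh\Fl_n$ for $n\ge3m$.
\end{lemma}

\begin{proof}
It suffices to find shifts $\cL_I$ $(I\in\mathbf{2}^m)$ of members of a full exceptional collection such that
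\begin{equation}\label{cubehom}
\hom(\cL_I,\cL_J)\simeq\begin{cases}\bQ&\text{if }I\subset J,\\0&\text{otherwise,}\end{cases}
\end{equation}
and such that composites of nonzero morphisms among them are nonzero. Indeed, their dg category has cohomology only in degree $0$ and is therefore formal. Choose nonzero morphisms $f_I\colon\cL_\emptyset\to\cL_I$, and normalize $g_{IJ}\colon\cL_I\to\cL_J$ by $g_{IJ}f_I=f_J$. Then $g_{JK}g_{IJ}=g_{IK}$, which identifies this category with $\bQ\mathbf{2}^m$.

Let $E\subset\bF_1$ be the exceptional curve and $H$ the pull-back of a line. The collection $(\cO,\cO(E),\cO(H),\cO(2H))$ is full and exceptional (\cite{Or1}), and $\hom(\cO,\cO(E))\simeq\bQ$. Exterior products of its members form a full exceptional collection on $(\bF_1)^n$. Let $\cL_I$ be the exterior product which has $\cO(E)$ in the positions $i\in I$ and $\cO$ elsewhere. The K\"unneth formula gives the required properties.

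On $\Fl_n$, let $U_1\subset\dots\subset U_n$ be the tautological bundles, and set $L_i=U_i/U_{i-1}$. The variety $\Fl_n$ is a tower of projective bundles whose $i$-th stage has fibre $\bP^{n-i}$ and tautological line bundle $L_i$. By \cite{Or1}, the line bundles $\bigotimes_iL_i^{a_i}$ with $0\le a_i\le n-i$ form a full exceptional collection in a suitable order. For $I\subset\{1,\dots,m\}$, set
\begin{equation}
\cL_I=\bigotimes_{i\in I}L_{3i-2}[1]\ \otimes\bigotimes_{i\le m,\ i\notin I}L_{3i-1}.
\end{equation}
These are shifts of members of that collection.

Let $B$ be the partial flag variety obtained by forgetting $U_{3i-2}$ and $U_{3i-1}$ for all $i\le m$. Then $\Fl_n$ is the fibre product over $B$ of the flag bundles $\pi_i\colon\Fl(\cV_i)\to B$ of the rank three bundles $\cV_i=U_{3i}/U_{3i-3}$. Factor $\pi_i$ through the bundle $\bP(\cV_i)$ of lines $L_{3i-2}\subset\cV_i$. Push-forward along the $\bP^1$-bundle $\Fl(\cV_i)\to\bP(\cV_i)$ sends $L_{3i-2}^{-1}\otimes L_{3i-1}$ to zero. It sends $L_{3i-1}^{-1}\otimes L_{3i-2}$ to
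\begin{equation}
(\cV_i/L_{3i-2})^\vee\otimes L_{3i-2}=\Omega^1_{\bP(\cV_i)/B}.
\end{equation}
Hence
\begin{equation}
\pi_{i*}\cO=\cO_B,\qquad\pi_{i*}(L_{3i-2}^{-1}\otimes L_{3i-1})=0,\qquad\pi_{i*}(L_{3i-1}^{-1}\otimes L_{3i-2})\simeq\cO_B[-1].
\end{equation}
Since $R\Gamma(B,\cO_B)=\bQ$, the relative K\"unneth formula gives \eqref{cubehom}. It also shows that the generator for $I\subset J$ is the product, over $i\in J\setminus I$, of the nonzero classes $L_{3i-1}\to L_{3i-2}[1]$. Composites of generators are therefore generators.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
By Proposition~\ref{poset} and \eqref{cube}, we have $\fa\preceq\bQ R\preceq\bQ\mathbf{2}^m$ for some $R$ and $m$. Lemma~\ref{geometry} completes the proof.
\end{proof}

\section{Applications}\label{sec:app}

\subsection{Phantoms}

We need Krah's example to be defined over $\bQ$.

\begin{lemma}\label{krahQ}
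There are ten points of $\bP^2(\bQ)$ on whose blow-up the collection \eqref{krahcoll} is exceptional and is not full, even after base change to $\bC$.
\end{lemma}

\begin{proof}
Consider the family of blow-ups over the space of ten distinct points of $\bP^2_\bQ$. The line bundles \eqref{krahcoll} extend to the total space. By semicontinuity they are exceptional on the fibres over an open subset $U$, which is nonempty by Theorem~\ref{krah}. Let $p\colon\mathcal{X}\to U$ be the restricted family.

The bundle $G=\cO\oplus\cO(H)\oplus\cO(2H)\oplus\bigoplus_i\cO(E_i)$ generates the derived category of each fibre. Apply to $G$ the operations
\begin{equation}
C\longmapsto\Cone\bigl(p^*p_*(C\otimes L^{-1})\otimes L\to C\bigr),
\end{equation}
where $L$ runs through \eqref{krahcoll} from last to first. They commute with base change. The resulting perfect complex $G'$ therefore restricts on each fibre to the projection of $G$ to the orthogonal of the collection. So the collection fails to be full exactly over the closed subset $p(\operatorname{Supp}G')$. By Theorem~\ref{krah} this subset is dense, and hence it equals $U$. Finally, $U$ has rational points because it is a nonempty open subset of $(\bP^2_\bQ)^{10}$.
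\end{proof}

\begin{proof}[Proof of Theorem~\ref{introapp}\,(i)]
Let $S$ be the surface of Lemma~\ref{krahQ}. By the blow-up formula (\cite{Or1}), it has a full exceptional collection of length $13$ over $\bQ$. By Theorem~\ref{main}, for large $n$ we have
\begin{equation}
\Coh W_n=\langle\Phi(\Coh S),F_1,\dots,F_s\rangle.
\end{equation}
Now extend scalars to $\bC$. Then $K_0(W_n)\simeq\bZ^{13+s}$. Let $M_1,\dots,M_{13}$ be the line bundles \eqref{krahcoll}, and let $\cP\ne0$ be their right orthogonal in $\Coh S_\bC$. We obtain
\begin{equation}
\Coh W_n=\langle\Phi(\cP),\Phi M_1,\dots,\Phi M_{13},F_1,\dots,F_s\rangle.
\end{equation}
The exceptional collection on the right has length $13+s$ and is not full. The group $K_0(\cP)$ is a direct summand of rank zero in a free abelian group, so it vanishes.
\end{proof}

\begin{remark}
Phantoms pass to any smooth projective $X$ with a morphism $f\colon X\to W_n$ such that $f_*\cO_X\simeq\cO_{W_n}$, since $f^*$ is then an embedding. For example, the forgetful maps give birational morphisms $\overline M_{0,2n+3}\to(\overline M_{0,5})^n\to(\bF_1)^n$. So $\overline M_{0,2n+3}$ contains a phantom for large $n$.

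The proof also gives a phantom in $\Perf\bC\mathbf{2}^m$ for large $m$. By \cite{FU}, this is the Fukaya--Seidel category of the Fermat cubic $z_1^3+\dots+z_m^3$.
\end{remark}

\subsection{Orbits of the braid group}

Let $X$ be a smooth projective variety over $\bQ$. The group $\Aut(\bC)$ acts on $\Coh X_\bC$ by semilinear autoequivalences. For an exceptional collection $\cE=(E_1,\dots,E_r)$ on $X_\bC$, set
\begin{equation}
\Stab(\cE)=\{\sigma\in\Aut(\bC)\mid\sigma E_i\simeq E_i\text{ for all }i\}.
\end{equation}
If $\Stab(\cE)=\Aut(\bC/L)$ for a number field $L\subset\bC$, we call $L$ the \emph{field of moduli} of $\cE$.

\begin{lemma}\label{invariant}
For $X=W_n$, the group $\Stab(\cE)$ is unchanged by mutations, by shifts and by autoequivalences of $\Coh X_\bC$.
\end{lemma}

\begin{proof}
Mutations and shifts are invertible operations which commute with the action of $\Aut(\bC)$. Since $W_n$ is Fano, its autoequivalences are composites of shifts, twists by line bundles and automorphisms (\cite{BO}). All line bundles on $W_n$ are defined over $\bQ$. The automorphism group is generated by its identity component together with the automorphisms of the fan in the toric case (\cite{Cox}), or the duality of flags in the case of $\Fl_n$ (\cite{Dem}). These extra generators are defined over $\bQ$. The identity component fixes every exceptional object by Proposition~\ref{rigid}.
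\end{proof}

The following auxiliary example uses spherical twists (\cite{ST}) and a double blow-up of the kind made familiar by Hironaka.

\begin{lemma}\label{threefold}
Let $L\subset\bC$ be a number field. There is a smooth projective threefold $X$ over $\bQ$, with a full exceptional collection over $\bQ$, such that $X_\bC$ has a full exceptional collection with field of moduli $L$.
\end{lemma}

\begin{proof}
Write $L=\bQ(\alpha)$, and let $p$ be the minimal polynomial of $\alpha$. In $(\bP^1)^3$ with affine coordinates $(t,y,z)$, let $C_1$ and $C_2$ be the closures of $\{y=z=0\}$ and $\{y=p(t),\ z=0\}$. Both are isomorphic to $\bP^1_\bQ$, and they meet exactly at the points $(\beta,0,0)$ with $p(\beta)=0$. Let $X$ be obtained by blowing up $C_1$ and then the strict transform of $C_2$. By \cite{Or1}, $X$ has a full exceptional collection $\cE=(E_1,\dots,E_r)$ over $\bQ$.

For each root $\beta$, let $\ell_\beta\subset X_\bC$ be the strict transform of the fibre of the first blow-up over $(\beta,0,0)$. Near this point, $x=p(t)-y$, $y$ and $z$ are \'etale coordinates in which both blow-ups are toric. They add the rays $u=e_y+e_z$ and $w=e_x+e_z$. The curve $\ell_\beta$ corresponds to the wall spanned by $e_x$ and $u$, and its wall relation is $e_y+w=e_x+u$. Thus the $\ell_\beta$ are disjoint smooth rational curves with normal bundle $\cO(-1)^{\oplus2}$.

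The sheaves $\cO_{\ell_\beta}$ are therefore pairwise orthogonal spherical objects. By \cite{ST}, the twists $T_\beta$ along them are autoequivalences with
\begin{equation}
T_\beta\cO_{\ell_\beta}\simeq\cO_{\ell_\beta}[-2],\qquad T_\beta\cO_{\ell_\gamma}\simeq\cO_{\ell_\gamma}\quad(\gamma\ne\beta).
\end{equation}
The collection $T_\alpha\cE$ is full and exceptional, and $\sigma(T_\alpha E_i)\simeq T_{\sigma(\alpha)}E_i$ for $\sigma\in\Aut(\bC)$. Hence $\Aut(\bC/L)\subset\Stab(T_\alpha\cE)$.

Conversely, suppose that $\sigma$ stabilizes $T_\alpha\cE$ and that $\beta=\sigma(\alpha)\ne\alpha$. Then $g=T_\beta^{-1}T_\alpha$ fixes every $E_i$ and sends $\cO_{\ell_\alpha}$ to $\cO_{\ell_\alpha}[-2]$. So
\begin{equation}
\hom(E_i,\cO_{\ell_\alpha})\simeq\hom(E_i,\cO_{\ell_\alpha})[-2]\qquad\text{for all }i.
\end{equation}
These complexes have bounded cohomology, so they are acyclic. This contradicts the fullness of $\cE$.
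\end{proof}

\begin{proposition}\label{fields}
Let $L\subset\bC$ be a number field. For every sufficiently large $n$, there is a full exceptional collection on $(W_n)_\bC$ with field of moduli $L$.
\end{proposition}

\begin{proof}
Let $X$ and $T_\alpha\cE$ be as in Lemma~\ref{threefold}. By Theorem~\ref{main}, for large $n$ there is a decomposition $\Coh W_n=\langle\Phi(\Coh X),F_1,\dots,F_s\rangle$ over $\bQ$. Then $(\Phi T_\alpha\cE,F_1,\dots,F_s)$ is a full exceptional collection on $(W_n)_\bC$. The objects $F_j$ are fixed by $\Aut(\bC)$, and $\Phi$ is fully faithful and commutes with $\Aut(\bC)$. Hence this collection has the same stabilizer as $T_\alpha\cE$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{introapp}\,(ii)]
Choose any finite set of number fields. By Proposition~\ref{fields}, for all large $n$ each of them is the field of moduli of a full exceptional collection on $W_n$. By Lemma~\ref{invariant}, collections with different fields of moduli lie in different orbits.
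\end{proof}

\subsection{Localizations of the coherent-constructible correspondence}

Let $\Sigma_n$ be the fan of $(\bF_1)^n$. The following corollary uses only \eqref{cube} and Lemma~\ref{geometry}.

\begin{corollary}\label{wrapped}
Let $Z$ be a compact real analytic manifold, and let $\Lambda\subset T^*Z$ be a closed conic subanalytic Lagrangian containing the zero section. For every sufficiently large $n$, there is an object $G$ of $\Sh^w_{\Lambda_{\Sigma_n}}(T^{2n})\simeq\Coh(\bF_1)^n$ such that $\Sh^w_\Lambda(Z)$ is the idempotent completion of
\begin{equation}
\Sh^w_{\Lambda_{\Sigma_n}}(T^{2n})/\langle G\rangle.
\end{equation}
If $\Sh^w_\Lambda(Z)$ is proper, it is an admissible subcategory of $\Coh(\bF_1)^n$.
\end{corollary}

\begin{proof}
Take $Q$ as in Proposition~\ref{stop}. By \eqref{cube} and Lemma~\ref{geometry}, we have $\Coh(\bF_1)^n=\langle\Perf\bC Q,F_1,\dots,F_s\rangle$. Let $G$ be the direct sum of the $F_j$ and of the microlocal skyscraper sheaves in Proposition~\ref{stop}. The first assertion follows from \eqref{ccc}.

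On ind-completions, the quotient functor has a fully faithful right adjoint. If the quotient is proper, this adjoint sends compact objects to objects having finite-dimensional morphism complexes from a full exceptional collection. Such objects are compact. So $\Sh^w_\Lambda(Z)$ embeds into $\Coh(\bF_1)^n$, and the embedding has a left adjoint. It also has a right adjoint, since $\Coh(\bF_1)^n$ is saturated.
\end{proof}

\appendix
\section{Categories over number fields}\label{app}

In this appendix we prove Theorem~\ref{introiff}. The main point is the following version of Proposition~\ref{poset}. We do not claim that the embedding is complemented.

\begin{theorem}\label{posetL}
Let $\fa$ be a directed dg category over a number field $L$. Then $\Perf\fa$ embeds into $\Perf LR$ for some poset $R$.
\end{theorem}

We may assume that $L\ne\bQ$. Write $L=\bQ(\alpha)$, and let $p(t)=\sum_{j=0}^mc_jt^j$ be the minimal polynomial of $\alpha$. We first construct a category over $\bQ$ in which $\alpha$ appears as a rigid parameter.

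Let $\fb$ be the dg category over $\bQ$ with objects $0,\dots,m$ which is freely generated by the following morphisms:
\begin{itemize}
\item closed morphisms $x_i,y_i\colon i-1\to i$ of degree $0$, for $1\le i\le m$;
\item morphisms $\eta_i\colon i-1\to i+1$ of degree $-1$, for $1\le i\le m-1$, with $d\eta_i=x_{i+1}y_i-y_{i+1}x_i$;
\item a morphism $\epsilon\colon0\to m$ of degree $-1$, with $d\epsilon=\sum_jc_j\,y_m\cdots y_{j+1}x_j\cdots x_1$.
\end{itemize}
It is directed. Identifying all objects and setting $y_i=1$ gives a dg functor $\iota\colon\fb\to B$ to the semi-free dg algebra
\begin{equation}
B=\bQ\langle x_i,\eta_i,\epsilon\rangle,\qquad d\eta_i=x_{i+1}-x_i,\qquad d\epsilon=\sum_jc_j\,x_j\cdots x_1.
\end{equation}
This algebra lies in degrees $\le0$, and $H^0(B)=\bQ[t]/(p)=L$.

The $y_i$ are among the free generators of $\fb$. So $B$ is the homotopy push-out of $\fb$ along the functor which contracts the chain $y_1,\dots,y_m$ to a point. In other words, $\iota$ is the dg localization at the $y_i$ (\cite[Section~8.2]{To}). We use two standard consequences (\cite{Dr, Nee}). Both remain valid after tensoring with $\bQ Q$ or with $L$.
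\begin{itemize}
\item[(a)] The restriction functor $\iota^*$ is fully faithful on derived categories.
\item[(b)] The induction functor $\iota_!$ induces an embedding of $\Perf\fb/\langle\Cone(y_i)\rangle$ into $\Perf B$. In particular, its essential image is closed under cones.
\end{itemize}

For a poset $Q$, define
\begin{equation}
\Psi\colon\Perf(\bQ Q\otimes\fb\otimes L)\longrightarrow\Perf LQ,\qquad\Psi(M)=\iota_!(M)\otimes_{B\otimes L}L,
\end{equation}
where $B\otimes L\to L$ sends each $x_i$ to $\alpha$ and the other generators to zero.

\begin{lemma}\label{adjoint}
The functor $\Psi$ has a fully faithful left adjoint.
\end{lemma}

\begin{proof}
Let $S$ denote $L$, regarded as a $B\otimes L$-module. The standard two-term bimodule resolution of a semi-free algebra shows that $\hom(S,S)$ is the complex
\begin{equation}
L\xrightarrow{\ 0\ }L^m\xrightarrow{\ J\ }L^m
\end{equation}
in degrees $0,1,2$. Up to signs, $J$ is the Jacobian matrix at $(\alpha,\dots,\alpha)$ of the polynomials $x_{i+1}-x_i$ and $\sum_jc_jx_j\cdots x_1$. The common kernel of its first $m-1$ rows is spanned by $(1,\dots,1)$. On this vector the last row takes the value $p'(\alpha)\ne0$. Hence $J$ is invertible and $S$ is exceptional.

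By (a), the finite-dimensional module $\iota^*S$ is exceptional as well. The right adjoint of $\Psi$ is $C\mapsto C\boxtimes\iota^*S$, and it is therefore fully faithful. Both categories are smooth and proper, so they have Serre functors. Conjugating the right adjoint by these gives a left adjoint, which is again fully faithful.
\end{proof}

\begin{lemma}\label{lift}
For every $N\in\Perf LQ$, there is an object $M\in\Perf(\bQ Q\otimes\fb)$, defined over $\bQ$, such that $\Psi(M\otimes L)\simeq N$.
\end{lemma}

\begin{proof}
The algebra $H^0(L\otimes B)=L\otimes_\bQ L$ contains the idempotent which projects onto the diagonal factor $L$. In the derived category of $L\otimes B$, this idempotent cuts out a direct summand $P$ of the free module of rank one. We regard $P$ as an $L$-$B$-bimodule. By construction, $P\otimes_BL$ is the diagonal $L$-$L$-bimodule.

As a $B$-module, $P$ is a summand of a free module of finite rank. Such summands are classified by finitely generated projective $H^0(B)$-modules. The one attached to $P$ is $L$, so $P\simeq B$ as a $B$-module.

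Set $\cN=N\otimes_LP$, which is a module over $\bQ Q\otimes B$. The object $N$ is an iterated cone of shifts of the modules $h_q\otimes L$. Hence $\cN$ is an iterated cone of shifts of the modules $h_q\otimes B$. These lie in the image of $\iota_!$, so (b) gives $\cN\simeq\iota_!M$ for some $M\in\Perf(\bQ Q\otimes\fb)$. Finally,
\begin{equation}
\Psi(M\otimes L)\simeq\cN\otimes_BL\simeq N\otimes_LP\otimes_BL\simeq N.\qedhere
\end{equation}
\end{proof}

\begin{proof}[Proof of Theorem~\ref{posetL}]
By induction on the number of objects and Lemma~\ref{extend}, it suffices to treat $\fa=(LQ)[N]$. Choose $M$ as in Lemma~\ref{lift}, and let $\Theta$ be the left adjoint of $\Psi$. Then
\begin{equation}
\hom(\Theta h_q,M\otimes L)\simeq\hom(h_q,\Psi(M\otimes L))\simeq N(q)
\end{equation}
as $LQ$-modules. By Lemmas~\ref{adjoint} and~\ref{extend}, $\Perf\fa$ embeds into the base change to $L$ of $\Perf(\bQ Q\otimes\fb)[M]$. The category $(\bQ Q\otimes\fb)[M]$ is directed over $\bQ$, so Proposition~\ref{poset} applies to it.
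\end{proof}

\begin{proof}[Proof of Theorem~\ref{introiff}]
Suppose that $\cA$ is defined over a number field, that is, it is the base change to $\bC$ of a dg category over a number field. After a finite extension of that field to a field $L$, the full exceptional collection is defined over $L$. This follows from the rigidity argument of Proposition~\ref{rigid}, applied to the moduli of objects of a smooth proper dg category (\cite{TV}). Thus $\cA\simeq\Perf(\fa\otimes_L\bC)$ for a directed $\fa$ over $L$. By Theorem~\ref{posetL}, \eqref{cube} and Lemma~\ref{geometry}, $\cA$ embeds into $\Coh(\bF_1)^n$ and into $\Coh\Fl_n$ for large $n$. The images are admissible, so (i) and (ii) hold.

Conversely, toric varieties and flag varieties are defined over $\bQ$. If $\cA$ embeds into the derived category of one of them, Proposition~\ref{rigid} shows that the members of its exceptional collection are defined over $\Qbar$. Finitely many perfect complexes over $\Qbar$ descend to a common number field. The dg category which they generate over that field is a model of $\cA$.
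\end{proof}

\end{document}
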